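\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\skw}{\operatorname{skw}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathsf n}
\newcommand{\nrm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jump}[1]{[\![#1]\!]}

\begin{document}

\title[Instance Optimal Adaptive Mixed Methods]{Instance Optimal Adaptive Mixed Methods for a Fourth-Order Elliptic Singular Perturbation Problem}
\author{Claude}
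\date{Autonomous unpublished manuscript}

\begin{abstract}
An adaptive algorithm without coarsening is given for the mixed methods of Huang and Tang for $\eps^2\Delta^2u-\Delta u=f$ with clamped boundary conditions. It is proved to be instance optimal, with constants independent of $\eps$, for every degree $k\ge2$, every Lipschitz polytope in any dimension and every $f\in L^2$. No regularity of the solution and no resolution of the boundary layer are assumed. On convex polygons and polyhedra the sharp $\eps$-uniform rate $N^{-1/(2d-2)}$ on bisection meshes with $N$ elements follows. The same counting argument shows that the standard adaptive finite element method with D\"orfler marking is instance optimal in every dimension.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we study the adaptive solution of
\begin{equation}\label{pde}
\begin{cases}
\eps^2\Delta^2u-\Delta u=f&\text{in }\Omega,\\
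u=\partial_nu=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Here $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded connected Lipschitz polytope, $f\in L^2(\Omega)$ and $\eps>0$. For small $\eps$ the condition $\partial_nu=0$ is met through a layer of width $\eps$.

Many discretizations of \eqref{pde} are stable uniformly in $\eps$; see \cite{NTW,BN,GLN} and, for recent work, \cite{HZ,STZ}. On quasi-uniform meshes their $\eps$-uniform energy error is typically $O(h^{1/2})$. Huang and Tang \cite{HT} introduced mixed methods of arbitrary degree $k$ in which $\partial_nu=0$ is a natural condition. Under regularity assumptions they proved the error bound $O(\eps^{1/2}+h^k)$, which is of optimal order as long as $\eps\lesssim h^{2k}$. Layer-adapted meshes \cite{FRW} cover all values of $\eps$, but rely on a description of the solution in advance. Whether adaptive algorithms can be proved to converge uniformly in the small parameter is one of the general questions raised in \cite{RS}.

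Robust a posteriori estimates for other discretizations of \eqref{pde} are given in \cite{DLZ,GT}. Convergence and optimal algebraic rates of adaptive methods are known for the Poisson equation \cite{Dorfler,Stevenson07,CKNS,CHX} and for plates \cite{HHX,HSX}, and robust error reduction is known for reaction--diffusion problems \cite{Stevenson05}. A stronger property is \emph{instance optimality}: every mesh produced is, up to constants, as good as the best mesh of its size. It can be enforced by coarsening \cite{BDD}. Without coarsening it was proved by Diening, Kreuzer and Stevenson \cite{DKS} for a modified maximum strategy, and extended in \cite{KS,IP}. These three papers treat second-order problems in two dimensions.

Let $(\sigma_\T,p_\T)$ be the approximation of $(\eps^2\nabla^2u,\nabla u)$ given by a method of \cite{HT} on a mesh $\T$, and let
\[
E(\T)^2=\eps^{-2}\|\eps^2\nabla^2u-\sigma_\T\|^2+\|\nabla u-p_\T\|^2+\osc^2(\T),
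\]
where $\osc$ is the usual oscillation of $f$. Our main result, Theorem~\ref{thm:main}, states that the adaptive meshes $\T_\ell$ of Section~\ref{sec:afem} satisfy
\begin{equation}\label{io}
E(\T_\ell)\le C_1E(\T)\quad\text{whenever}\quad \#\T_\ell-\#\T_0\ge C_2(\#\T-\#\T_0).
\end{equation}
Here $\T$ is any conforming bisection mesh, and $C_1,C_2$ are independent of $\eps$, $f$ and $\ell$. Thus one algorithm is optimal before, during and after the resolution of the layer. Under the regularity assumption of \cite{HT} we deduce
\[
E(\T_\ell)\lesssim(\#\T_\ell)^{-1/(2d-2)}\|f\|\qquad\text{for all }0<\eps\le1,
\]
and we show that the exponent is sharp. In the plane this is twice the exponent that $O(h^{1/2})$ gives. To our knowledge, \eqref{io} is the first optimality result for an adaptive method for \eqref{pde} that is uniform in $\eps$.

The proof has two new ingredients. First, an unresolved layer contributes an error of order $\eps^{1/2}$ that no fixed number of refinements removes, so the usual estimator reduction fails. We weight the jumps of $p_\T$ by $\rho(h)=\eps h/(\eps+h)$, a smooth form of the weight $\min\{\eps,h\}$ familiar from \cite{Verfurth}. The decrease of this weight under bisection controls the change of the discrete solution (Theorem~\ref{thm:drel}). This leads to a greedy marking that may bisect an element several times.

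Second, we compare $\T_\ell$ with the common \emph{coarsening} of a competitor $\T$ and a later adaptive mesh $\T_{\ell+J}$. Each bisection of the competitor is then charged at most $J$ times (Lemma~\ref{lem:count}). The bound needed for common coarsenings is related to the lower diamond estimate of \cite{DKS}. The idea that a greedy method must soon select part of any good competitor appears in Zhang's analysis of orthogonal matching pursuit \cite{Zhang}. The argument also gives instance optimality of the standard method with D\"orfler marking in every dimension, which we have not seen proved.

We do not treat the case $k=1$ of \cite{HT}, anisotropic meshes or inexact solvers, and we report no computations.

Section~\ref{sec:method} describes the meshes and the mixed methods. Sections~\ref{sec:apriori} and~\ref{sec:apost} contain the a priori and a posteriori analysis. Instance optimality and the uniform rates are proved in Section~\ref{sec:afem}. Section~\ref{sec:other} treats the standard adaptive method.

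\section{Mixed Methods on Bisection Meshes}\label{sec:method}

\subsection{Notation}
We write $(\cdot,\cdot)_G$ and $\|\cdot\|_G$ for the inner product and norm of $L^2(G)$, and $|\cdot|_{j,G}$ for the $H^j$ seminorm. The subscript $\Omega$ is omitted. Let $\mathbb M=\mathbb R^{d\times d}$, and let $\skw$ denote the skew-symmetric part. For a vector field $q$ put $(\nabla q)_{ij}=\partial_jq_i$ and $\curl q=\nabla q-(\nabla q)^\intercal$. On matrices, $\div$ and $\curl$ act row by row. Piecewise polynomials are differentiated elementwise. On a face with unit normal $n$, $\Pi$ is the matrix of the tangential projection and $\jump{\cdot}$ is the jump, which means the trace on $\partial\Omega$.

The constants in $\lesssim$ and $\eqsim$ depend only on $d$, $k$, $\Omega$, the initial mesh and, in Section~\ref{sec:afem}, the marking parameter. They never depend on $\eps$ or $f$.

For pairs $y=(S,p)$ of a matrix field and a vector field set
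\[
\langle y,y'\rangle=\eps^2(S,S')+(p,p'),\qquad\nrm{y}^2=\langle y,y\rangle .
\]
With $D\phi=(\nabla^2\phi,\nabla\phi)$ and $z=Du$, the weak form of \eqref{pde} is $\langle z,D\phi\rangle=(f,\phi)$ for all $\phi\in H_0^2(\Omega)$.

\subsection{Bisection meshes}
We use the bisection rule of Maubach and Traxler \cite{Maubach,Traxler}. The initial conforming simplicial mesh $\T_0$ is assumed to satisfy the matching condition of \cite[Section 4]{Stevenson08}. Let $\mathbb T$ be the set of its conforming refinements. The following facts are proved in these papers.
\begin{enumerate}[(M1)]
\item The descendants of $\T_0$ fall into finitely many similarity classes.
\item For each $n\ge0$ the simplices of generation $n$ form a mesh $\mathcal U_n\in\mathbb T$.
\item If, starting from $\T_0$, one bisects an element and restores conformity $n$ times in succession, the number of elements grows by at most $Cn$.
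\end{enumerate}
Since $\Omega$ is Lipschitz, vertex patches are connected through faces. By (M1), touching elements have comparable size, and vertex patches have finitely many shapes up to similarity.

For a simplex $K$ put
\[
h=h_K=|K|^{1/d},\qquad \rho=\frac{\eps h}{\eps+h},\qquad \kappa=\frac{h^2}{\eps+h}.
\]
On a face we use the values of an adjacent element. A bisection multiplies $h$ by $\gamma=2^{-1/d}$. Let $\B(\T)$ be the set of simplices that were bisected to create $\T$, so that $\#\B(\T)=\#\T-\#\T_0$. We write $\T\le\T_*$ if $\B(\T)\subset\B(\T_*)$. The partitions $\T\vee\T'$ and $\T\wedge\T'$ correspond to $\B(\T)\cup\B(\T')$ and $\B(\T)\cap\B(\T')$. Each of their elements belongs to $\T$ or to $\T'$.

\begin{lemma}
If $\T,\T'\in\mathbb T$, then $\T\vee\T'$ and $\T\wedge\T'$ belong to $\mathbb T$.
\end{lemma}
\begin{proof}
Let $T\in\T$ and $T'\in\T'$ be intersecting elements of the new partition. By symmetry it suffices to show that $T\cap T'$ is a subsimplex of $T$. For $\wedge$, the simplex $T'$ is a union of elements of $\T$. So $T\cap T'$ is a convex union of subsimplices of $T$, hence a subsimplex. For $\vee$, we have $T\subset K$ for some $K\in\T'$. So $T\cap T'$ is the intersection of $T$ with the subsimplex $K\cap T'$ of $K$, hence a subsimplex of $T$.
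\end{proof}

\subsection{The mixed methods}
Fix $k\ge2$ and $(r,m)\in\{(k-1,k),(k,k),(k,k+1)\}$. Let $\PP_j$ and $\mathbb H_j$ be the polynomials of degree at most $j$ and the homogeneous polynomials of degree $j$. The local spaces of \cite{HT} are
\[
\Sigma=\PP_r(\mathbb M)+\PP_{k-1}(\mathbb R^d)\otimes x+(x\otimes x)\mathbb H_{m-2},\qquad V=\PP_{k-1}(\mathbb R^d)+x\,\mathbb H_{m-2}.
\]
They do not depend on the element. They satisfy $\div\Sigma=V$, $\div V=\PP_{m-2}$, $V\subset\PP_r(\mathbb R^d)$ and $\nabla V\subset\Sigma$. By \cite[Section 3.1]{HT}, normal traces in $\PP_r(F;\mathbb R^d)$ on the faces $F$ and moments against $\nabla V$ can be prescribed independently in $\Sigma$. The same holds in $V$ for normal traces in $\PP_{k-1}(F)$ and moments against $\nabla\PP_{m-2}$. The space $V$ is a Brezzi--Douglas--Marini or Raviart--Thomas space.

We use the hybridized form of the methods \cite[Section 5.1]{HT}. Let $M_\T$ consist of the triples $v=(v_0,v_b,v_g)$ with $v_0\in\PP_{m-2}(T)$ on each element and $(v_b,v_g)\in\PP_{k-1}(F)\times\PP_r(F;\mathbb R^d)$ on each face, where $v_b$ and $v_g$ vanish on $\partial\Omega$. On each $T$ define $\nabla_wv\in V$ and $\nabla_w^2v\in\Sigma$ by
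\begin{align*}
(\nabla_wv,q)_T&=-(v_0,\div q)_T+(v_b,q\cdot n)_{\partial T}&&\forall\,q\in V,\\
(\nabla_w^2v,\tau)_T&=-(\nabla_wv,\div\tau)_T+(v_g,\tau n)_{\partial T}&&\forall\,\tau\in\Sigma.
\end{align*}
Let $X_\T$ be the space of pairs that lie in $\Sigma\times V$ on each element, and let $D_\T v=(\nabla_w^2v,\nabla_wv)\in X_\T$. The discrete solution is the unique $u_\T\in M_\T$ with
\begin{equation}\label{method}
\langle D_\T u_\T,D_\T v\rangle=(f,v_0)\qquad\forall\,v\in M_\T .
\end{equation}
We put $z_\T=D_\T u_\T$, which is $(\eps^{-2}\sigma_\T,p_\T)$ in the notation of the introduction. Let $Q$ and $Q_b$ be the $L^2$ projections onto $\PP_{m-2}$ on elements and onto $\PP_{k-1}$ on faces. For $\R\subset\T$ set
\[
\osc^2(\R)=\sum_{T\in\R}h_T^2\|f-Qf\|_T^2,\qquad E(\T)^2=\nrm{z-z_\T}^2+\osc^2(\T).
\]

For $\phi\in H^2(T)$ let $I\phi$ be the triple of $L^2$ projections of $\phi$, $\phi|_F$ and $\nabla\phi|_F$. Integration by parts shows that
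\begin{equation}\label{commute}
D_\T I\phi\ \text{ is the $L^2(T)$ projection of $D\phi$ onto }\Sigma\times V.
\end{equation}
The statement about the second component needs only $\phi\in H^1(T)$.

For $y=(S,q)\in X_\T$ put $\psi=\eps^2\div S-q$. The definitions give
\begin{equation}\label{green}
\langle y,D_\T v\rangle=\sum_{T\in\T}\Big[(\div\psi,v_0)_T-(\psi\cdot n,v_b)_{\partial T}+\eps^2(Sn,v_g)_{\partial T}\Big].
\end{equation}
We say that $y$ is \emph{in equilibrium with} $g$ if $\div\psi=g$ and both $Sn$ and $\psi\cdot n$ are continuous across interior faces. For $g$ piecewise in $\PP_{m-2}$ this is equivalent to $\langle y,D_\T v\rangle=(g,v_0)$ for all $v\in M_\T$. The property persists on every refinement of $\T$, and it implies $\langle y,D\phi\rangle=(g,\phi)$ for $\phi\in H_0^2(\Omega)$. In particular, $z_\T$ is in equilibrium with $Qf$.

\subsection{Some inequalities}
For a triple $v$ on a single element define
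\[
\nn_T(v)^2=\kappa^{-2}\big(\|v_0\|_T^2+h\|v_b\|_{\partial T}^2\big)+\eps^2h^{-1}\|v_g\|_{\partial T}^2 .
\]

\begin{lemma}\label{lem:local}
Let $q=\nabla_wv$ and $R=\nabla_w^2v-\nabla q$ on $T$.
\begin{enumerate}[\rm(a)]
\item $\|q\|_T\lesssim h^{-1}\|v_0\|_T+h^{-1/2}\|v_b\|_{\partial T}$. The converse holds if $\int_Tv_0=0$.
\item $\|R\|_T\eqsim h^{-1/2}\|v_g-q\|_{\partial T}$ and $\|R\|_T\lesssim h\|\nabla R\|_T$.
\item $\nrm{D_\T v}_T\lesssim\nn_T(v)$. If $\int_Tv_0=0$ and $\int_Tq=0$, then $\|q\|_T\lesssim h\|\nabla_w^2v\|_T$ and $\nn_T(v)\lesssim\nrm{D_\T v}_T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $q'\in V$ and $\tau\in\Sigma$ we have
\[
(q-\nabla v_0,q')_T=(v_b-v_0,q'\cdot n)_{\partial T},\qquad(R,\tau)_T=(v_g-q,\tau n)_{\partial T}.
\]
By the degrees of freedom recalled above, $q=0$ forces $v_0=v_b$ to be constant. Likewise $R=0$ holds exactly when $v_g=q$, and $\nabla_w^2v=0$ forces $v_g=q$ to be constant.

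Let $a_i$ and $\lambda_i$ be the vertices and barycentric coordinates of $T$. The matrices $e\otimes\lambda_i(x-a_i)$ with $e\in\mathbb R^d$ lie in $\Sigma$ because $k\ge2$. They have zero normal trace, so they are orthogonal to $R$. Their integrals span $\mathbb M$. Hence $\nabla R=0$ forces $R=0$.

Equivalence of norms in finite dimensions and scaling give (a) and (b). They also give $h^{-1}\|q\|_T+h^{-1/2}\|v_g\|_{\partial T}\lesssim\|\nabla_w^2v\|_T$ when $\int_Tq=0$. Since $h/\kappa=1+\eps/h$, (c) follows.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $w$ be a piecewise polynomial of degree at most $k+3$ on $\T\in\mathbb T$, and let $s\in\{1,2\}$. There is $\phi\in H_0^s(\Omega)$ such that, for all $T\in\T$,
\begin{equation}\label{smooth1}
\sum_{j\le s}h^{2j}|w-\phi|_{j,T}^2\lesssim\sum_{F\cap T\ne\emptyset}\ \sum_{j<s}h^{2j+1}\|\jump{\nabla^jw}\|_F^2 .
\end{equation}
For $s=2$ it follows that
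\begin{equation}\label{smooth2}
\nrm{D(w-\phi)}_T^2+\nn_T(I(w-\phi))^2\lesssim\kappa^{-2}\sum_{F\cap T\ne\emptyset}\big(h\|\jump w\|_F^2+h^3\|\jump{\nabla w}\|_F^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $a$ be a vertex with hat function $\lambda_a$. On its patch, let $w_a$ be the $L^2$ projection of $w$ onto the piecewise polynomials of degree at most $k+3$ whose jumps of order less than $s$ vanish on all faces containing $a$, boundary faces included. There are finitely many patch shapes. So the scaled $H^s$ norms of $w-w_a$ on the elements of the patch are bounded by the scaled jumps of $w$ on these faces.

Mollify the indicator function of $\{\lambda_a>1/(2d+2)\}$ at a small multiple of the local mesh size, and normalize. This gives a smooth partition of unity $\chi_a$ on $\overline\Omega$ with $|\nabla^j\chi_a|\lesssim h^{-j}$ and $\chi_a=0$ near $\{\lambda_a=0\}$. The function $\phi=\sum_a\chi_aw_a$ has no jumps of order less than $s$, so $\phi\in H_0^s(\Omega)$. The identity $w-\phi=\sum_a\chi_a(w-w_a)$ gives \eqref{smooth1}. The trace inequality and $\kappa^{-1}=h^{-1}+\eps h^{-2}$ give \eqref{smooth2}.
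\end{proof}

\section{A Priori Error Analysis}\label{sec:apriori}

\subsection{Refinement}
The first lemma follows the treatment of the mixed Poisson problem in \cite{CHX}. A star marks objects attached to $\T_*$.

\begin{lemma}\label{lem:nested}
Let $\T\le\T_*$ and $\R=\T\setminus\T_*$. Then $E(\T_*)\lesssim E(\T)$, and
\begin{align}
\nrm{z_*-z_\T}&\lesssim\nrm{z_\T-D_*v}+\osc(\R)\qquad\forall\,v\in M_*,\label{hyp1}\\
\nrm{z-z_\T}&\lesssim\nrm{z_\T-D\phi}+\osc(\T)\qquad\forall\,\phi\in H_0^2(\Omega),\label{hyp2}\\
\nrm{z_*-z_\T}^2&\le\nrm{z-z_\T}^2-\nrm{z-z_*}^2+C\osc(\R)\,\nrm{z-z_*}.\label{qo}
\end{align}
\end{lemma}
\begin{proof}
The pair $e=z_*-z_\T\in X_*$ is in equilibrium with $g=Q_*f-Qf$. This function vanishes outside $\R$ and has mean zero on each $T\in\R$. Choose $\varphi\in H_0^1(T;\mathbb R^d)$ with $\div\varphi=g$ and $|\varphi|_{1,T}\lesssim\|g\|_T$. Its canonical $V$-interpolant $\varphi_*$ on $\T_*$, extended by zero, has continuous normal traces. It satisfies $\div\varphi_*=g$ in $T$ and $\|\varphi_*\|_T\lesssim h_T\|g\|_T$. Thus $(g,v_0)_T=-(\varphi_*,\nabla_wv)_T$, and
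\begin{equation}\label{data}
|\langle e,D_*v\rangle|=|(g,v_0)|\lesssim\osc(\R)\,\nrm{D_*v}\qquad\forall\,v\in M_*.
\end{equation}
Inserting \eqref{data} in $\nrm e^2=\langle e,D_*(u_*-v)\rangle+\langle e,D_*v-z_\T\rangle$ gives \eqref{hyp1}. The proof of \eqref{hyp2} is the same, with $\langle z-z_\T,D\phi\rangle=(f-Qf,\phi)\lesssim\osc(\T)\|\nabla\phi\|$.

By \eqref{commute} and \eqref{data},
\[
|\langle e,z-z_*\rangle|=|\langle e,D_*(I_*u-u_*)\rangle|\lesssim\osc(\R)\nrm{z-z_*}.
\]
This is \eqref{qo}. Together with $\osc(\T_*)\le\osc(\T)$ it gives $E(\T_*)\lesssim E(\T)$.
\end{proof}

\subsection{Coarsening and quasi-best approximation}
For $y=(S,q)\in X_\T$ and an interior face $F$ put
\[
j_F(y)^2=\kappa^2h^{-1}\|\jump{\psi\cdot n}\|_F^2+\eps^2h\|\jump{Sn}\|_F^2 .
\]
If $y$ is a polynomial pair on a simplex $K$ with face $F$, inverse inequalities give
\begin{equation}\label{inv}
\kappa^2h^{-1}\|\psi\cdot n\|_F^2+\eps^2h\|Sn\|_F^2\lesssim\nrm y_K^2 .
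\end{equation}
The next proof uses the technique of Gudi \cite{Gudi}.

\begin{lemma}\label{lem:medius}
Every $y\in X_\T$ satisfies $E(\T)^2\lesssim\nrm{z-y}^2+\osc^2(\T)+\sum_Fj_F(y)^2$, where $F$ runs over the interior faces.
\end{lemma}
\begin{proof}
Write $y-z_\T=D_\T v+y^0$ with $v\in M_\T$ and $y^0\perp D_\T M_\T$. Then $y^0$ is in equilibrium with $0$, so it is orthogonal to $z$ and $z_\T$. Hence $\nrm{y^0}^2=\langle y-z,y^0\rangle$, and $\nrm{y^0}\le\nrm{y-z}$. Moreover,
\[
\nrm{D_\T v}^2=\mathcal E(v),\qquad\text{where}\quad\mathcal E(v'):=\langle y,D_\T v'\rangle-(f,v_0').
\]

On each $T$ let $w$ be the affine function such that $w$ and $\nabla w$ have the same means as $v_0$ and $\nabla_wv$. Lemma~\ref{lem:local}(c) gives $\nn_T(v-Iw)+\|\nabla w\|_T\lesssim\nrm{D_\T v}_T$. Since $v_b$ and $v_g$ are single-valued and vanish on $\partial\Omega$,
\[
\sum_F\Big(\kappa^{-2}h\|\jump w\|_F^2+(\eps^2h^{-1}+h)\|\jump{\nabla w}\|_F^2\Big)\lesssim\nrm{D_\T v}^2,
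\]
with the sum over all faces. By \eqref{smooth2} there is $\phi\in H_0^2(\Omega)$ with
\[
\nrm{D\phi}^2+\sum_T\nn_T(v-I\phi)^2\lesssim\nrm{D_\T v}^2 .
\]
By \eqref{commute},
\[
\mathcal E(I\phi)=\langle y-z,D\phi\rangle+(f-Qf,\phi)\lesssim\big(\nrm{y-z}+\osc(\T)\big)\nrm{D_\T v}.
\]
By \eqref{green}, with $g=\div\psi-Qf$,
\[
\mathcal E(v-I\phi)\lesssim\Big(\sum_T\kappa^2\|g\|_T^2+\sum_Fj_F(y)^2\Big)^{1/2}\nrm{D_\T v}.
\]
Finally let $b_T$ be the element bubble and $\chi=b_T^2g\in H_0^2(T)$. Then
\[
\|g\|_T^2\lesssim(g,\chi)_T=\langle y-z,D\chi\rangle+(f-Qf,\chi)_T,\qquad\nrm{D\chi}\lesssim\kappa^{-1}\|g\|_T.
\]
So $\kappa\|g\|_T\lesssim\nrm{y-z}_T+h\|f-Qf\|_T$. Collecting the estimates proves the lemma.
\end{proof}

\begin{theorem}\label{thm:meet}
For all $\T,\T'\in\mathbb T$,
\begin{equation}\label{meet}
E(\T\wedge\T')\lesssim E(\T)+E(\T').
\end{equation}
If $\omega_T$ is the union of $T$ and its face neighbours, then
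\begin{equation}\label{best}
E(\T)^2\lesssim\sum_{T\in\T}\min_{y\in\Sigma\times V}\nrm{z-y}_{\omega_T}^2+\osc^2(\T).
\end{equation}
\end{theorem}
\begin{proof}
On $\T\wedge\T'$ let $y=z_\T$ on the elements that belong to $\T$, and $y=z_{\T'}$ on the others. Then $\nrm{z-y}+\osc(\T\wedge\T')\lesssim E(\T)+E(\T')$. By equilibrium, $j_F(y)=0$ on faces between elements of the same kind.

Let $F$ separate $T\in\T$ from $T'\in\T'\setminus\T$. Then $F$ is a face of $\T$, and the other element $K\in\T$ at $F$ lies in $T'$. Since $z_\T$ is in equilibrium, the jumps in $j_F(y)$ are traces from $K$ of the quantities belonging to the polynomial pair $z_\T-z_{\T'}$. So \eqref{inv} gives $j_F(y)\lesssim\nrm{z_\T-z_{\T'}}_K$. Each $K$ occurs at most $d+1$ times, and Lemma~\ref{lem:medius} yields \eqref{meet}.

For \eqref{best}, let $y|_T=y_T$ be the minimizer on $\omega_T$. On $F=T\cap T'$, \eqref{inv} gives
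\[
j_F(y)\lesssim\nrm{y_T-y_{T'}}_{T'}\le\nrm{z-y_T}_{\omega_T}+\nrm{z-y_{T'}}_{\omega_{T'}}.
\]
Apply Lemma~\ref{lem:medius} again.
\end{proof}

\section{Robust A Posteriori Error Analysis}\label{sec:apost}

\subsection{The estimator}
Let $y=(S,p)\in X_\T$, and let $K$ be an element of $\T$ or a descendant of one. With $h$, $\rho$ and $Q$ taken on $K$, define
\begin{align*}
\xi^2(K;y)={}&h^2\|\curl p\|_K^2+h\|\Pi\jump p\|_{\partial K}^2+\rho^2h^2\|\nabla(S-\nabla p)\|_K^2+h^2\|f-Qf\|_K^2\\
&+\eps^2\Big(h^2\|\curl S\|_K^2+h^2\|\nabla\skw S\|_K^2+h\|\jump S\Pi\|_{\partial K}^2\Big),\\
\eta^2(K;y)={}&\xi^2(K;y)+\rho\|\jump p\|_{\partial K}^2,\\
\zeta^2(K;y)={}&\xi^2(K;y)+\rho^2h^{-1}\|\jump p\|_{\partial K}^2 .
\end{align*}
The jumps vanish off the faces of $\T$. For sets of simplices we sum the squares. The estimator is $\eta(\T)=\eta(\T;z_\T)$, and $\zeta$ measures the gain from one bisection.

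A finite set $\M$ of simplices is \emph{admissible} for $\T$ if each member is an element of $\T$ or a child of another member. Bisecting all members gives a partition $\T+\M$, which need not be conforming.

\begin{lemma}\label{lem:est}
Let $y,y'\in X_\T$.
\begin{enumerate}[\rm(a)]
\item For $\R\subset\T$ we have $|\eta(\R;y)-\eta(\R;y')|+|\xi(\R;y)-\xi(\R;y')|\lesssim\nrm{y-y'}$.
\item For admissible $\M$,
\[
(1-\gamma)\zeta^2(\M;y)\le\eta^2(\T;y)-\eta^2(\T+\M;y)\le\zeta^2(\M;y).
\]
\item If $K'$ is a descendant of $K$, then $\zeta(K';y)\lesssim\zeta(K;y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from inverse inequalities and $\rho\le\min\{\eps,h\}$.

For (b) it suffices to consider one bisection. The values of $\xi^2$ on the two children add up to at most $\gamma\xi^2(K)$. Their values of $\|\jump p\|^2$ add up to $\|\jump p\|^2_{\partial K}$. Since $\gamma>1/2$,
\[
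\rho(h)-\rho(\gamma h)=\frac{(1-\gamma)\eps^2h}{(\eps+h)(\eps+\gamma h)}\in\big[(1-\gamma)\rho^2h^{-1},\ \rho^2h^{-1}\big].
\]

For (c), clearly $\xi(K')\le\xi(K)$. On each face of $K$ the jump $\jump p$ is a polynomial, so $\|\jump p\|_{\partial K'}^2\lesssim(h'/h)^{d-1}\|\jump p\|_{\partial K}^2$. The weight $\rho^2/h$ grows by at most the factor $h/h'$ from $K$ to $K'$, and $d\ge2$.
\end{proof}

\subsection{Discrete reliability}
Write $u_\T=(u_0,u_b,u_g)$, $z_\T=(S,p)$ and $R=S-\nabla p$, and evaluate $\xi$ at $z_\T$. Let $T^+$ be the set of elements that touch an element touching $T$. For $\R\subset\T$ put $\R^+=\bigcup_{T\in\R}T^+$, so that $\#\R^+\lesssim\#\R$. By Lemma~\ref{lem:local}(b),
\begin{equation}\label{R}
\rho\|R\|_T+\rho h^{-1/2}\|u_g-p\|_{\partial T}\lesssim\xi(T).
\end{equation}

\begin{lemma}\label{lem:pot}
\begin{enumerate}[\rm(a)]
\item There is $\phi\in H_0^1(\Omega)$ such that, for all $T\in\T$,
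\[
\|p-\nabla\phi\|_T+h^{-1/2}\|u_b-Q_b\phi\|_{\partial T}\lesssim\xi(T^+).
\]
\item There is $\phi\in H_0^2(\Omega)$ such that, for all $T\in\T$ with $h_T\le\eps$,
\[
\nrm{z_\T-D\phi}_T+\nn_T(u_\T-I\phi)\lesssim\xi(T^+).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A curl-free polynomial field is a gradient. By norm equivalence there is on each $T$ a polynomial $w$ with $\|p-\nabla w\|_T\lesssim h\|\curl p\|_T$. Normalize it by $\int_T(w-u_0)=0$. Lemma~\ref{lem:local}(a), applied to $u_\T-Iw$, gives $h^{-1/2}\|u_b-Q_bw\|_{\partial T}\lesssim\xi(T)$. The Poincar\'e inequality on a face reads
\begin{equation}\label{facep}
\|\jump w\|_F\lesssim\|Q_b\jump w\|_F+h\|\Pi\jump{\nabla w}\|_F .
\end{equation}
Here $Q_b\jump w=\jump{Q_bw-u_b}$ and $\Pi\jump{\nabla w}=\Pi\jump p+\Pi\jump{\nabla w-p}$. So $h^{-1/2}\|\jump w\|_F$ is bounded by $\xi$ on the elements adjacent to $F$. Lemma~\ref{lem:smooth} with $s=1$ and the trace inequality give (a).

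(b) We first bound $\skw S$. Let $A$ be a constant skew matrix and $\lambda_a$ a hat function. The pair $(\lambda_aA,0)$ lies in $X_\T$. It is in equilibrium with $0$, because $\psi=\eps^2A\nabla\lambda_a$ is piecewise constant and $\psi\cdot n$ involves only the tangential gradient of $\lambda_a$. So it is orthogonal to $z_\T$, that is, $\int_\Omega\lambda_a\skw S=0$. On interior faces $\jump S=\jump S\Pi$, since $Sn$ is continuous. The broken Poincar\'e inequality on a vertex patch now bounds $\eps\|\skw S\|_T$ by $\xi$ on the elements touching $T$.

A symmetric polynomial matrix with curl-free rows is a Hessian. So on each $T$ there is $w\in\PP_{k+3}$ with
\[
\alpha_T:=\|S-\nabla^2w\|_T\lesssim h\|\curl S\|_T+\|\skw S\|_T .
\]
Hence $\eps\alpha_T$ is also bounded by $\xi$ on the elements touching $T$. Normalize $w$ by $\int_T(w-u_0)=0$ and $\int_T(\nabla w-p)=0$.

Suppose $h_T\lesssim\eps$, so that $\rho\eqsim h$ and $\kappa\eqsim h^2/\eps$. Lemma~\ref{lem:local}(c), \eqref{commute}, the Poincar\'e inequality and \eqref{R} give
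\begin{equation}\label{potw}
\nn_T(u_\T-Iw)\lesssim\eps\alpha_T,\qquad\|p-\nabla w\|_T\lesssim h(\|R\|_T+\alpha_T)\lesssim\xi(T)+\eps\alpha_T .
\end{equation}
Since $u_b$ and $u_g$ are single-valued and vanish on $\partial\Omega$, the first bound controls $Q_b\jump w$ and the mean of $\jump{\nabla w}$ on each face. The tangential derivative of $\jump{\nabla w}$ is $\jump S\Pi+\jump{\nabla^2w-S}\Pi$. The Poincar\'e inequality on $F$ and \eqref{facep} yield
\[
h^{-3}\|\jump w\|_F^2+h^{-1}\|\jump{\nabla w}\|_F^2\lesssim h\|\jump S\Pi\|_F^2+\sum_{T'\supset F}\alpha_{T'}^2
\]
on every face that touches an element with $h_T\le\eps$. Now (b) follows from \eqref{smooth2} and \eqref{potw}.
\end{proof}

\begin{theorem}\label{thm:drel}
Let $\T\le\T_*$. There is an admissible set $\M\supset\B(\T_*)\setminus\B(\T)$ for $\T$ with
\[
\#\M\lesssim\#\T_*-\#\T,\qquad\nrm{z_*-z_\T}\lesssim\zeta(\M;z_\T).
\]
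\end{theorem}
\begin{proof}
Let $\B=\B(\T_*)\setminus\B(\T)$ and $\R=\T\setminus\T_*$. Let $n\ge0$ be the first generation in which all simplices have $h\le\eps$. Simplices of earlier generations have $h\gtrsim\eps$.

We use \eqref{hyp1} with a test function $v\in M_*$ built as in \cite{CP}. On the elements and faces common to both meshes, $v$ keeps the values of $u_\T$. Then $D_*v=z_\T$ on $\T\cap\T_*$, and only the new elements $K\in\T_*\setminus\T$ matter. If $K\subset T\in\R$ has a common face, that face is a face of $T$ and $h_K\eqsim h_T$.

\emph{Step 1: all members of $\B$ have generation at least $n$.} Take $\phi$ from Lemma~\ref{lem:pot}(b), and let $v=I_*\phi$ on the new elements and faces. On a new element $K\subset T$, the triple $v-I_*\phi$ equals $u_\T-I\phi$ on the common faces and vanishes otherwise. Since $z_\T|_K\in\Sigma\times V$, \eqref{commute} and Lemma~\ref{lem:local}(c) give
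\[
\sum_{K\subset T}\nrm{z_\T-D_*v}_K^2\lesssim\nrm{z_\T-D\phi}_T^2+\nn_T(u_\T-I\phi)^2 .
\]
Therefore
\begin{equation}\label{step1}
\nrm{z_*-z_\T}\lesssim\xi(\R^+;z_\T).
\end{equation}

\emph{Step 2: all members of $\B$ have generation less than $n$.} Take $\phi$ from Lemma~\ref{lem:pot}(a). On the new elements and faces let $v_0$ and $v_b$ be the projections of $\phi$. On each new interior face let $v_g$ be the trace of $p$ from one side. Put $q=\nabla_wv$. As in Step 1, now with Lemma~\ref{lem:local}(a), we get $\|q-p\|_T\lesssim\xi(T^+)$ for $T\in\R$.

On a new element $K$ write
\[
\nabla_w^2v-S=(\nabla_w^2v-\nabla q)+\nabla(q-p)-R .
\]
Lemma~\ref{lem:local}(b), inverse inequalities and $\eps\lesssim h_K$ give
\[
\eps\|\nabla_w^2v-S\|_K\lesssim\eps h_K^{-1/2}\|v_g-p\|_{\partial K}+\|q-p\|_K+\eps\|R\|_K .
\]
Here $\rho\eqsim\eps$. So \eqref{R} bounds the terms with $R$ and the terms on common faces. On the other faces $|v_g-p|\le|\jump p|$, and $\eps^2h_K^{-1}\|\jump p\|_{\partial K}^2\lesssim\zeta^2(K';z_\T)$ for the parent $K'\in\B$ of $K$. Therefore
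\begin{equation}\label{step2}
\nrm{z_*-z_\T}\lesssim\zeta(\B\cup\R^+;z_\T).
\end{equation}

\emph{Step 3: the general case.} Let $\widehat\T=\T\vee(\T_*\wedge\mathcal U_n)$, with discrete solution $\hat z$. Step 2 applies to $\T\le\widehat\T$, and Step 1 applies to $\widehat\T\le\T_*$. Let $\widehat\R=\widehat\T\setminus\T_*$, and form $\widehat\R^+$ in $\widehat\T$. By \eqref{step1} and Lemma~\ref{lem:est}(a),
\[
\nrm{z_*-\hat z}\lesssim\xi(\widehat\R^+;\hat z)\lesssim\xi(\widehat\R^+;z_\T)+\nrm{\hat z-z_\T}.
\]
Together with \eqref{step2}, this proves the theorem for $\M=\B\cup\R^+\cup\widehat\R^+$. This set is admissible, and $\#\M\lesssim\#\B$.
\end{proof}

\subsection{Reliability and efficiency}
\begin{theorem}\label{thm:equiv}
$\eta(\T)\eqsim E(\T)$ for all $\T\in\mathbb T$.
\end{theorem}
\begin{proof}
Let $\widehat\T=\T\vee\mathcal U_n$ with $n$ as above, and let $\hat z$ be its discrete solution. Theorem~\ref{thm:drel} and Lemma~\ref{lem:est}(b) give $\nrm{\hat z-z_\T}\lesssim\eta(\T)$. All elements of $\widehat\T$ have $h\le\eps$. So \eqref{hyp2} and Lemmas~\ref{lem:pot}(b) and~\ref{lem:est} give
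\[
\nrm{z-\hat z}\lesssim\xi(\widehat\T;\hat z)\lesssim\eta(\widehat\T;z_\T)+\nrm{\hat z-z_\T}\lesssim\eta(\T).
\]
Hence $E(\T)\lesssim\eta(\T)$.

For the converse we use element and face bubbles $b_T$ and $b_F$, as in \cite{Carstensen}. Since $u\in H_0^1(\Omega)$, we have $(\nabla u,\div\Phi)=0$ for every skew $\Phi\in H^1(\Omega;\mathbb M)$. Integrate $(p-\nabla u,\div\Phi)$ by parts on each element. Take first $\Phi=b_T\curl p$, and then $\Phi=b_F(t\otimes n-n\otimes t)$, where $t$ extends $\Pi\jump p$ constantly along $n$. This gives
\[
h\|\curl p\|_T+h^{1/2}\|\Pi\jump p\|_{\partial T}\lesssim\|p-\nabla u\|_{\omega_T}.
\]
The same argument applies to the rows of $S$, because $\partial_iu\in H_0^1(\Omega)$. Also $h\|\nabla\skw S\|_T\lesssim\|\skw S\|_T\le\|S-\nabla^2u\|_T$.

Next,
\[
\|R\|_T^2\lesssim(R,b_TR)_T=(S-\nabla^2u,b_TR)_T+(p-\nabla u,\div(b_TR))_T .
\]
Since $\rho\le\min\{\eps,h\}$, it follows that $\rho h\|\nabla R\|_T\lesssim\rho\|R\|_T\lesssim\nrm{z-z_\T}_T$. Finally let $e=p-\nabla u$, so that $\jump p=\jump e$ and $\nabla e=S-\nabla^2u-R$. The multiplicative trace inequality gives
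\[
\rho\|e\|_{\partial T}^2\lesssim\|e\|_T^2+\rho^2\|\nabla e\|_T^2\lesssim\nrm{z-z_\T}_T^2 .
\]
Summation proves $\eta(\T)\lesssim E(\T)$.
\end{proof}

\section{Instance Optimal Adaptive Methods}\label{sec:afem}

\subsection{The algorithm}
Fix $\theta>0$. For $\ell=0,1,\dots$ perform the following steps.
\begin{enumerate}[1.]
\item \emph{Solve.} Compute $z_\ell=z_{\T_\ell}$ from \eqref{method}, and $\eta_\ell=\eta(\T_\ell)$.
\item \emph{Mark.} Start with $\M_\ell=\emptyset$. While $\zeta^2(\M_\ell;z_\ell)<\theta\eta_\ell^2$, add to $\M_\ell$ a simplex $K$ of $\T_\ell+\M_\ell$ for which $\zeta(K;z_\ell)$ is largest.
\item \emph{Refine.} Let $\T_{\ell+1}\ge\T_\ell$ be the coarsest mesh in $\mathbb T$ with $\M_\ell\subset\B(\T_{\ell+1})$.
\end{enumerate}
A pass through the marking loop needs two new values of $\zeta$ and no linear solve. Performing the marked bisections in their order of selection, we obtain from (M3)
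\begin{equation}\label{closure}
\#\T_L-\#\T_0\lesssim\sum_{\ell<L}\#\M_\ell .
\end{equation}

\begin{lemma}\label{lem:mark}
There is $\theta_*\in(0,1)$, independent of $\eps$ and $f$, such that the following holds for $0<\theta\le\theta_*$. The marking loop terminates. If $\T_\ell\le\T_*$ and $\eta(\T_*)\le\eta_\ell/2$, then $\#\M_\ell\lesssim\#\T_*-\#\T_\ell$.
\end{lemma}
\begin{proof}
We may assume $\eta_\ell>0$, and we evaluate $\zeta$ at $z_\ell$. Let $\M'$ be any admissible set, and let $\M$ be the result of $\#\M'$ greedy selections. Let $t$ be the largest value of $\zeta^2$ on $\T_\ell+\M$, attained at $K_*$, and let $C$ be the square of the constant in Lemma~\ref{lem:est}(c).

Every $K\in\M'\setminus\M$ lies in an element of $\T_\ell+\M$, so $\zeta^2(K)\le Ct$. Every $K\in\M$ was preferred to a simplex containing $K_*$, so $t\le C\zeta^2(K)$. Hence $\zeta^2(\M')\le(1+C^2)\zeta^2(\M)$. Consequently the loop stops after at most $\#\M'$ passes whenever
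\begin{equation}\label{bulk}
\zeta^2(\M')\ge(1+C^2)\theta\eta_\ell^2 .
\end{equation}

Under uniform refinement $\eta(\,\cdot\,;z_\ell)$ tends to zero. So by Lemma~\ref{lem:est}(b) some $\M'$ has $\zeta^2(\M')\ge\eta_\ell^2/2$, and the loop terminates for small $\theta$.

Given $\T_*$, take $\M'$ from Theorem~\ref{thm:drel}. By Lemma~\ref{lem:est},
\[
\eta_\ell^2\le\zeta^2(\M')+\eta^2(\T_*;z_\ell)\le\zeta^2(\M')+2\eta(\T_*)^2+C'\nrm{z_*-z_\ell}^2\le C''\zeta^2(\M')+\tfrac12\eta_\ell^2 .
\]
Thus \eqref{bulk} holds for $\theta\le\theta_*:=1/(2C''(1+C^2))$, where we may assume $C''\ge1$.
\end{proof}

From now on $0<\theta\le\theta_*$.

\subsection{Linear convergence}
\begin{lemma}\label{lem:linear}
There is $\alpha\in(0,1)$, independent of $\eps$ and $f$, such that $E(\T_{\ell+j})\lesssim\alpha^jE(\T_\ell)$ for all $\ell,j\ge0$.
\end{lemma}
\begin{proof}
We follow \cite{CKNS,CFPP}. Lemma~\ref{lem:est}(b) gives $\eta^2(\T_{j+1};z_j)\le(1-(1-\gamma)\theta)\eta_j^2$. By Lemma~\ref{lem:est}(a), for some $\alpha_0<1$,
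\[
\eta_{j+1}^2\le\alpha_0\eta_j^2+C\nrm{z_{j+1}-z_j}^2 .
\]
Put $e_j=\nrm{z-z_j}$ and $o_j=\osc(\T_j)$. We have $\osc^2(\T_j\setminus\T_{j+1})\lesssim o_j^2-o_{j+1}^2$. So \eqref{qo} and Theorem~\ref{thm:equiv} give, for every $\delta>0$,
\[
\nrm{z_{j+1}-z_j}^2\le e_j^2-e_{j+1}^2+\delta\eta_{j+1}^2+C_\delta(o_j^2-o_{j+1}^2).
\]
Choose $\delta$ with $\alpha_0+C\delta<1$, and sum over $\ell\le j<L$. Letting $L\to\infty$ yields $s_\ell:=\sum_{j\ge\ell}\eta_j^2\le C'\eta_\ell^2$. Then $s_{\ell+1}\le(1-1/C')s_\ell$, so $\eta_{\ell+j}^2\le C'(1-1/C')^j\eta_\ell^2$. Apply Theorem~\ref{thm:equiv}.
\end{proof}

\subsection{Instance optimality}
The next lemma does not refer to a particular discretization.

\begin{lemma}\label{lem:count}
Let $E:\mathbb T\to[0,\infty)$, let $\T_0\le\T_1\le\cdots$ be meshes in $\mathbb T$, and let $n_\ell\ge0$. Assume that there are $C\ge1$ and $\alpha,\beta\in(0,1)$ such that
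\begin{enumerate}[\rm(i)]
\item $E(\T_*)\le CE(\T)$ whenever $\T\le\T_*$;
\item $E(\T\wedge\T')\le C(E(\T)+E(\T'))$ for all $\T,\T'$;
\item $E(\T_{\ell+j})\le C\alpha^jE(\T_\ell)$ for all $\ell,j$;
\item $n_\ell\le C(\#\T_*-\#\T_\ell)$ whenever $\T_\ell\le\T_*$ and $E(\T_*)<\beta E(\T_\ell)$;
\item $\#\T_L-\#\T_0\le C\sum_{\ell<L}n_\ell$ for all $L$.
\end{enumerate}
Then \eqref{io} holds with $C_1,C_2$ depending only on $C$, $\alpha$ and $\beta$.
\end{lemma}
\begin{proof}
Choose $C_1\ge C$ and an integer $J\ge1$ with $C^3(C_1^{-1}+\alpha^J)<\beta$. Put $C_2=C^2J+1$. Suppose that $E(\T_L)>C_1E(\T)$. By (i), $\T\ne\T_0$. Also by (i), every $\ell<L$ satisfies $E(\T)<CC_1^{-1}E(\T_\ell)$, and in particular $E(\T_\ell)>0$. For such $\ell$ consider
\[
\T_*=\T_\ell\vee(\T\wedge\T_{\ell+J}).
\]
By (i), (ii) and (iii),
\[
E(\T_*)\le C^2\big(E(\T)+E(\T_{\ell+J})\big)\le C^3(C_1^{-1}+\alpha^J)E(\T_\ell)<\beta E(\T_\ell).
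\]
So (iv) gives
\[
n_\ell\le C\,\#\Big(\B(\T)\cap\big(\B(\T_{\ell+J})\setminus\B(\T_\ell)\big)\Big).
\]
A given simplex lies in $\B(\T_{\ell+J})\setminus\B(\T_\ell)$ for at most $J$ values of $\ell$. Hence $\sum_{\ell<L}n_\ell\le CJ\,\#\B(\T)$. By (v), $\#\T_L-\#\T_0<C_2(\#\T-\#\T_0)$. This is the contrapositive of \eqref{io}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $0<\theta\le\theta_*$. There are $C_1,C_2$, depending only on $d$, $k$, $\Omega$, $\T_0$ and $\theta$, with the following property. For all $\eps>0$, $f\in L^2(\Omega)$, $\ell\ge0$ and $\T\in\mathbb T$,
\[
\#\T_\ell-\#\T_0\ge C_2(\#\T-\#\T_0)\quad\Longrightarrow\quad E(\T_\ell)\le C_1E(\T).
\]
Here $E(\T)^2$ is in turn bounded by the local best approximation errors and the oscillation in \eqref{best}.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:count} with $n_\ell=\#\M_\ell$. Conditions (i), (ii) and (iii) are contained in Lemma~\ref{lem:nested}, Theorem~\ref{thm:meet} and Lemma~\ref{lem:linear}. Condition (iv) follows from Lemma~\ref{lem:mark} and Theorem~\ref{thm:equiv}. Condition (v) is \eqref{closure}.
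\end{proof}

\subsection{Uniform convergence rates}
Let $\bar u\in H_0^1(\Omega)$ solve $-\Delta\bar u=f$. In this subsection only, we make the regularity assumption of \cite{HT}: for $0<\eps\le1$,
\begin{equation}\label{reg}
|\bar u|_2\lesssim\|f\|,\qquad|u-\bar u|_1+\eps|u|_2+\eps^2|u|_3\lesssim\eps^{1/2}\|f\| .
\end{equation}
It holds on convex polygons and polyhedra; see \cite[Lemma 5.1]{NTW} and \cite[Lemma 4]{GLN}.

\begin{theorem}\label{thm:rates}
Assume \eqref{reg}, and let $N_\ell=\#\T_\ell$.
\begin{enumerate}[\rm(a)]
\item $E(\T_\ell)\lesssim N_\ell^{-1/(2d-2)}\|f\|$ for all $0<\eps\le1$.
\item If $\bar u\in H^{k+1}(\Omega)$, then $E(\T_\ell)\lesssim\eps^{1/2}\|f\|+N_\ell^{-k/d}|\bar u|_{k+1}$.
\item Suppose $\nabla\bar u\not\equiv0$ on $\partial\Omega$. There is $c_f>0$ such that for every $N$ some $\eps\in(0,1]$ satisfies $E(\T)\ge c_fN^{-1/(2d-2)}$ for all $\T\in\mathbb T$ with $\#\T\le N$.
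\end{enumerate}
\end{theorem}
\begin{proof}
Normalize $\|f\|=1$. In \eqref{best} choose $y=(0,q)$, with $q$ a local polynomial approximation of $\nabla\bar u$. On a uniform mesh of size $t$ this gives $E\lesssim\eps^{1/2}+t$, and $E\lesssim\eps^{1/2}+t^k|\bar u|_{k+1}$ if $\bar u\in H^{k+1}(\Omega)$. Theorem~\ref{thm:main} now gives (b).

(a) By Theorem~\ref{thm:main} it suffices to find, for each $t\in(0,1]$, a mesh with $E\lesssim t$ and $O(t^{2-2d})$ elements. If $t\ge\eps^{1/2}$, a uniform mesh will do. So let $t<\eps^{1/2}$, and put
\[
\delta=\dist(\cdot,\partial\Omega),\qquad\mu=\min\{1,\eps^{-1/2}(\eps+\delta)\}.
\]
We claim that
\begin{equation}\label{weighted}
\|\mu\nabla^2u\|+\eps\|\mu\nabla^3u\|\lesssim1 .
\end{equation}
On $\{\delta\le4\eps\}$ this follows from \eqref{reg}. Cover the rest by balls $B$ with centre $x$ and radius $s=\min\{\delta(x)/4,\eps^{1/2}\}\ge\eps$, such that the doubled balls have bounded overlap. Differentiate \eqref{pde} with respect to $x_i$, and test with $\chi^4(\partial_iu-c_i)$, where $\chi$ is a cutoff for $B$ and $c_i$ is the mean of $\partial_i\bar u$ on $2B$. The resulting Caccioppoli inequality and the Poincar\'e inequality give
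\[
\|\nabla^2u\|_B+\eps\|\nabla^3u\|_B\lesssim s^{-1}|u-\bar u|_{1,2B}+|\bar u|_{2,2B}+\|f\|_{2B}.
\]
On $B$ we have $\mu\le1$ and $\mu\lesssim\eps^{-1/2}s$. Summation and \eqref{reg} prove \eqref{weighted}.

Bisect each simplex $K$ as long as $h_K>t\min_K\mu$, and restore conformity afterwards. The function $t\mu$ is $1$-Lipschitz, so every simplex created in the first stage has $h_K\gtrsim t\max_K\mu$. By (M3) the number of elements is at most a constant times
\[
\int_\Omega(t\mu)^{-d}\lesssim t^{-d}\eps^{1-d/2}\le t^{2-2d}.
\]
With constant pairs $y$ in \eqref{best}, the Poincar\'e inequality and \eqref{weighted} give $E\lesssim t$.

(c) Let $A=\|\nabla\bar u\|_{\partial\Omega}^2>0$, and let $t\in(0,1)$ be small. Replace $\T$ by its overlay with a uniform mesh in which $h\le t$. This adds at most $C_t$ elements and increases $E$ by at most a constant factor.

Let $\Gamma$ be the union of the boundary faces whose elements have $h\ge\eps/t$. Then $|\partial\Omega\setminus\Gamma|\lesssim(N+C_t)(\eps/t)^{d-1}$. Choose $\eps=cN^{-1/(d-1)}$, with $c=c(t,f)\le1$ so small that $\|\nabla\bar u\|_\Gamma^2\ge A/2$. On a face $F\subset\Gamma$ of $T$ we have $\rho\eqsim\eps$ and
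\[
\eps\|p-\nabla\bar u\|_F^2\lesssim\eps h^{-1}\|p-\nabla\bar u\|_T^2+\eps h|\bar u|_{2,T}^2\le t\|p-\nabla\bar u\|_T^2+\eps t|\bar u|_{2,T}^2,
\]
where $z_\T=(S,p)$. By \eqref{reg} and Theorem~\ref{thm:equiv},
\[
\eps A\lesssim\eps\|p\|_\Gamma^2+t\big(E(\T)^2+\eps\big)\lesssim E(\T)^2+t\eps .
\]
For $t$ small in terms of $A$, this gives $E(\T)^2\gtrsim\eps A$.
\end{proof}

Part (b) shows that the adaptive method retains the order of convergence found in \cite{HT}. Part (c) shows that neither a higher degree nor another choice of bisection meshes improves the uniform exponent in (a).

\section{Connection to Other Methods}\label{sec:other}
Lemma~\ref{lem:count} also applies to the standard adaptive method of \cite{CKNS} for $-\Delta\bar u=f$, $\bar u\in H_0^1(\Omega)$. That method uses continuous Lagrange elements of degree $k\ge1$, the residual estimator, and a D\"orfler set $\M_\ell$ of minimal cardinality. Let
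\[
E(\T)^2=\|\nabla(\bar u-\bar u_\T)\|^2+\sum_{T\in\T}o(T)^2
\]
be its total error, where $o(T)$ is $h_T$ times the $L^2(T)$ distance of $f$ from the polynomials of the fixed degree used in \cite{CKNS}.

\begin{theorem}
Let $d\ge2$, and let the marking parameter be below the threshold for optimal rates in \cite{CKNS}. Then the standard adaptive method satisfies \eqref{io}, with constants independent of $f$.
\end{theorem}
\begin{proof}
Take $n_\ell=\#\M_\ell$ in Lemma~\ref{lem:count}. Condition (i) holds because the spaces are nested, and (v) follows from (M3). In \cite[Sections 4 and 5]{CKNS} it is proved that a quantity equivalent to $E(\T_\ell)$ contracts, which is (iii). It is also proved there that $\T_\ell\setminus\T_*$ satisfies the D\"orfler criterion when $E(\T_*)\le\beta E(\T_\ell)$ for a fixed small $\beta$. By minimality of $\M_\ell$ this gives (iv).

By Veeser's theorem \cite{Veeser}, on shape-regular meshes with face-connected patches the best $H_0^1$ error of Lagrange elements is equivalent to the $\ell^2$ sum of the elementwise best errors. Hence
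\[
E(\T)^2\eqsim\sum_{T\in\T}\Big(\min_{w\in\PP_k}\|\nabla(\bar u-w)\|_T^2+o(T)^2\Big).
\]
Each summand depends only on $T$, and every element of $\T\wedge\T'$ belongs to $\T$ or to $\T'$. This proves (ii).
\end{proof}

\end{document}
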